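# Exponential-algebraic closedness and quasiminimality for Weierstrass functions

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\Lambda=\mathbb Z+\mathbb Z\tau$, let $E=\mathbb C/\Lambda$, and let $\exp=(\wp,\wp'):\mathbb C\to E$. For a point $p=(z,w)$ of $\mathbb G_a^n\times E^n$ and $\ell\in\mathbb Z^n$, put $p_\ell=(z_\ell,w_\ell)=\sum\ell_i(z_i,w_i)$. A subspace $M\subset\mathbb Q^n$ thus gives a projection $p\mapsto p_M$, defined up to isogeny.

An irreducible variety $V\subset\mathbb C^n\times E^n$ is *rotund* if $\dim V_M\ge\dim M$ for all $M$. It is *additively free* if no $z_\ell$ with $\ell\ne0$ is constant on it. A *solution* is a point of $V$ with $w=\exp z$.

The Existential Closedness problem asks whether free rotund varieties have solutions. Zilber [Zi] posed it for $e^z$, and Bays and Kirby [BK] for abelian exponentials. Aslanyan, Eterović and Kirby [AEK] studied it for the $j$-function, where Aslanyan [As] has now solved it.

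For exponential maps, solutions are known to exist in these cases:

- $V$ dominates $\mathbb C^n$ [BM, AKM];
- $V$ is the product of a linear space and a variety [Ga1, Ga2];
- for $e^z$, the image of $V$ in $\mathbb C^n$ is a curve [MM].

The main motivation is *quasiminimality*: every definable subset of $\mathbb C$ should be countable or co-countable. This is known for blurred exponentiation [Ki] and for complex powers [GK], and it fails for some entire functions [De]. To my knowledge, neither property was known for the exponential map of any torus or abelian variety.

**Theorem A.** Suppose there is $C$ such that
$$|a+b\tau+c\tau^2|\ge(2+|a|+|b|+|c|)^{-C}\quad\text{for all }(a,b,c)\in\mathbb Z^3\setminus\{0\}.\tag{D}$$
Then for every $n$, the solutions are Zariski dense in every additively free rotund $V\subset\mathbb C^n\times E^n$.

Condition (D) holds for almost every $\tau$. It also holds if $E$ is defined over $\overline{\mathbb Q}$ and has no complex multiplication. Indeed, [DH], applied to the two periods, gives $|\tau-\alpha|\gg H(\alpha)^{-C}$ for algebraic $\alpha$ of degree at most 2. By [BK, Theorem 1.9], Zariski density of solutions in all free rotund varieties implies quasiminimality. Rescaling the lattice does not affect Theorem A, so we obtain:

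**Theorem B.** If $\wp$ has algebraic invariants and no complex multiplication, then $(\mathbb C,+,\cdot,\wp)$ is quasiminimal.

The proof does not cover curves with complex multiplication, or $e^z$.

**Outline.** Section 3 finds a place at infinity where the equations do not degenerate. Section 5 solves the equations near that place, given a generic solution of a smaller boundary system. Section 6 obtains generic solutions by counting lattice points.

Throughout, "definable" means definable with parameters in $\mathbb R_{\rm an}$ or an elementary extension.

## 2. Forms, conormal spaces and norms

Let $\omega$ be the invariant form with $\exp^*\omega=dz$. For $\ell$ with coefficients in any field, write $\omega_\ell=\sum\ell_iw_i^*\omega$ and $\theta_\ell=\sum\ell_i\,dz_i-\omega_\ell$. We identify rational subspaces with their scalar extensions.

**Lemma 1** (Ax [Ax]). Let $\mathcal T$ be a set of derivations of a field $F$, with constants $C$. Let $p$ be an $F$-point and $M_0=\{\ell\in\mathbb Q^n:w_\ell\text{ is constant}\}$. Suppose that a subspace $H\subset C^n$ satisfies $H\cap M_0=0$ and that $\theta_H$ vanishes on $\mathcal T$. Then $\theta:H\otimes F\to\Omega_{F/C}$ is injective. Hence $\operatorname{td}(F'/C)\ge\dim H+\operatorname{rank}\mathcal T|_{F'}$ for every subfield $F'\supset C(p)$.

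We recall the reason. Lie derivatives along $\mathcal T$ kill these closed forms, so a minimal relation has constant coefficients. An exact regular form vanishes, so the relation lies in $M_0$.

**Lemma 2.** Let $k$ be algebraically closed, and let $p$ be a point over a finitely generated extension $F$.

(a) For $H\subset k^n$, the kernel of $\omega:H\otimes F\to\Omega_{F/k}$ has dimension $\max_M[\dim(H\cap M)-\operatorname{td}(w_M/k)]$, over rational $M$.

(b) The point $p$ is rotund over $k$ if and only if $\theta_1,\dots,\theta_n$ are independent.

(c) If $\operatorname{td}(p_M/k)>\dim M$ for all $0\neq M\subset M'$, then the foliation $\theta_{M'}=0$ has constants $k$.

*Proof.* Let $C$ be the constants of the foliation $\theta_H=0$. The forms $\theta_H$ span the differentials of $C$, so Lemma 1 gives
$$\dim\ker\theta|_H\le\dim(H\cap M_0)-\operatorname{td}(C/k).$$
Taking $z=0$ gives the nontrivial inequality in (a). If $H$ is rational, then $p_{H\cap M_0}$ is constant, which gives (b) and (c). ∎

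Let $W\subset E^n$ have codimension $d$ over an algebraically closed field $K$. Let $B_w\subset K^n$ be its conormal space at a smooth point, and let $\mathcal P(W)$ be the span of the lines $\bigwedge^dB_w$. A $d$-dimensional space $L$ is *transversal* to $W$ if $\mathcal P(W)$ does not vanish on it.

We allow $W$ to come with a product decomposition. Rational subspaces and bases must then respect it.

A *norm* $N$ is given by a rational basis $e_j$ and weights $N_j$ in an ordered group: $N(\sum c_je_j)=\max|c_j|N_j$, with $K$ trivially valued. It induces norms on duals and exterior powers. Any two norms have a common basis. If $M_1\subset\dots\subset M_s$ is the filtration by weights, put $\operatorname{gr}W=\prod W_i$, where $W_i$ is a component of a general fibre of $W_{M_i}\to W_{M_{i-1}}$.

**Lemma 3.**

(a) $\mathcal P(W)$ is constant in connected algebraic families of effective cycles.

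(b) The leading forms of the elements of maximal norm in $\mathcal P(W)$ span $\mathcal P(\operatorname{gr}W)$.

(c) If $L$ is not transversal to the irreducible variety $W$, then $\operatorname{rank}(M|_L)<\dim M-\dim W_M$ for some rational $M$.

*Proof.* (a) We may work over $\mathbb C$. A $d$-vector is killed by $\mathcal P(W)$ exactly when its contraction $\eta$ with the volume form satisfies $\int_W\eta\wedge\bar\eta=0$. This depends only on the homology class.

(b) For general $w$, the space $\operatorname{gr}B_w$ is the sum of the conormal spaces of the successive fibres. Vary $w$ in the last fibre, use (a), and continue downwards.

(c) Apply Lemma 2(a) to $H=L^\perp$, one factor of $W$ at a time. ∎

Let $L$ be transversal to $W$ and defined over a valued extension of $K$. Let $\lambda$ generate $\bigwedge^dL$. For weights in the divisible value group, put
$$\gamma(N)=\frac{\|\lambda\|_N\,\max_P N(P)}{\max_P|P(\lambda)|}\ge1,\qquad P\in\mathcal P(W).$$
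Call $N$ *stable* if $\gamma(N)=1$. By Lemma 3(b), this means that the reduction $\bar L$ with respect to $N$ is transversal to $\operatorname{gr}W$. The next argument follows Langton [La].

**Lemma 4.** For every $N$ there is a stable $N^\sharp$ with $\gamma(N)^{-C}N\le N^\sharp\le\gamma(N)^CN$, where $C$ depends only on $n$.

*Proof.* In a fixed basis, $\log\gamma$ is a maximum of affine functions of the $\log N_j$. Their slopes lie in a finite set. So do their constant terms, because a finite-dimensional $K$-space takes finitely many absolute values. Thus only finitely many functions occur as the basis varies, and $\gamma$ has a minimum.

Suppose a minimiser is not stable. Apply Lemma 3(c) to $\bar L$ and $\operatorname{gr}W$, and lower the weights slightly on the resulting $M$. This decreases $\gamma$, a contradiction.

For the bound, take a basis common to $N$ and a minimiser, and apply Hoffman's error bound for linear inequalities. ∎

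## 3. A balanced place at infinity

For an Abhyankar valuation, differential forms carry the Kähler norm [Te]. The forms $dy_i/y_i$ are orthonormal whenever the transcendence basis $(y_i)$ has algebraically independent leading terms. The dual norm of a derivation is $\sup_f|\partial f|/|f|$. Pullbacks of invariant forms have norm at most 1.

Consider the following *data* over an algebraically closed field $K$:

- a finitely generated extension $F$, a point $w^0\in E^{n_0}(F)$, and a subspace $H\subset K^{n_0}$;
- a product variety $W\subset E^n$ of codimension $d$;
- a vector $z\in F^n$, and a subspace $L_0\subset K^n$ of dimension $d-e$, where $e\ge1$ and $\operatorname{td}(F/K)=\dim H+e$.

Write $\omega_H$ also for the wedge of the pullbacks under $w^0$ of a basis of $H$. Let $\iota$ be contraction with $\bigwedge^{d-e}L_0$. We require that the top forms
$$\Theta_P=\omega_H\wedge(\iota P)(dz),\qquad P\in\mathcal P(W),$$
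are not all zero, and we put $|\Theta|_v=\max_P|\Theta_P|_v$. If $\mathcal T$ is the space of derivations killed by the forms from $H$, then $L=L_0\oplus\mathcal Tz$ is transversal to $W$.

Fix a generic $w\in W$, treated as a constant, and put $B=B_w\cap L_0^\perp$. Let $D(N)=\max_PN(\iota P)$, which is the norm of $\bigwedge^eB$. Call $N$ *admissible* for $v$ if its weights are at least 1 and $|\ell(z)|_v\le N(\ell)$ for all $\ell\in L_0^\perp$. In that case $|\Theta|_v\le D(N)$.

**Theorem 5.** There are a divisorial valuation $v$ of $F/K$ and an admissible $N$ with $|\Theta|_v=D(N)>1$.

*Proof.* We use induction on $\operatorname{td}(F/K)$.

**Step 1: an extremal pair.** Let $\kappa\le1$ be the supremum of $\log|\Theta|_v/\log D(N)$ over admissible pairs with $D(N)>1$.

We first show that $\kappa>0$. Choose $P$ with $\Theta_P\neq0$ and $\iota P=b_1\wedge\dots\wedge b_e$. Give $K(b_1(z),\dots,b_e(z))$ the degree valuation. The locus of $w^0$ over this field is transversal to $H^\perp$. By Lemma 3(a), so is a component of its reduction. That component gives an extension $v$ with $|\Theta_P|_v=\prod|b_i(z)|>1$.

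Next we show that $\kappa$ is attained. In a fixed basis, admissibility can be tested on the finitely many $\ell\in L_0^\perp$ of minimal support, up to scalars. Take a log resolution of these functions $\ell(z)$ and of a basis of the forms $\Theta_P$. For monomial valuations, the admissible pairs form finitely many rational polyhedral cones, on which $\log|\Theta|$ and $\log D$ are piecewise linear. By resolution in families and Noetherian induction on $\mathrm{GL}_n$, only finitely many such cones and functions occur as the basis varies. So $\kappa$ is attained, say at $(v,N)$.

Evaluating the same monomials at the centre of a valuation shows that
$$|\Theta|_{v'}\le D(N')^\kappa\tag{1}$$
also holds for admissible pairs in which $v'$ is Abhyankar of higher rank. We must prove that $\kappa=1$.

**Step 2: limit data.** Take $N^\sharp$ stable for $L$. Rescale it so that the projection $L\to\mathcal T$, $\xi\mapsto\partial_\xi$, has operator norm 1.

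By stability, $B_w\to L^*$ is an isometry. For $b\in B$ we have $b(\xi)=\partial_\xi b(z)$, so $N^\sharp(b)\le|b(z)|\le N(b)$. Replacing $N$ by $\max(N,N^\sharp)$ therefore preserves $D(N)$. So assume $N^\sharp\le N$.

Adjoin a transcendental constant $t$, with the Gauss valuation, such that $|t|$ generates all the values in use. The residue field $G$ has the same transcendence degree over $K$ as $F$. Bars denote reduction after division by the appropriate power of $t$. Let $L_1$ and $\mathcal T'$ be the kernel and image of $\bar L\to\operatorname{Der}G$. Let $e'\ge1$ be the rank of $\mathcal T'$, and let $K'$ be its constants.

*Claim.*

1. The space $L_1$ is defined over $K'$.
2. For some $H'\subset H$, the forms from $H'$ are independent in $\Omega_{G/K'}$ and cut out $\mathcal T'$.
3. There is $z'\in G^n$ with $\bar\partial_\xi z'\equiv\bar\xi\pmod{L_1}$ for all $\bar\xi\in\bar L$.

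Let $\Phi$ be a model of $F$. On $\Phi\times L_0$, let $\zeta$ be the vector $z+l$ in $N^\sharp$-orthonormal coordinates. We can regard $L$ as an integrable distribution there, on which $d\zeta$ is the inclusion.

Let $\xi,\eta\in L$ have norm at most 1, with $|\partial_\eta|<1$. Then $\partial_\xi\eta=\partial_\eta\xi+[\xi,\eta]$. The first term reduces to zero and the second reduces into $L_1$. So $L_1$ is stable under $\mathcal T'$, which proves (1) of the claim.

Choose $d$ coordinates of $\zeta$ which give an isometry on $L$. The dual vector fields commute and preserve the valuation ring. Taylor expansion along them gives a point $Q$ of $\Phi\times L_0$ over the bounded power series in $x_1,\dots,x_d$.

Inside $\operatorname{Frac}G[[x]]$, let $S_0$ be generated over $G$ by the Taylor series of the elements of $G$. Let $S=S_0(\bar\zeta)$, where $\bar\zeta$ is the reduction of $\zeta(Q)-\zeta(Q(0))$. Linear disjointness from constants gives $\operatorname{td}(S_0/G)=\operatorname{td}(G/K')$.

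Let $M_0$ consist of the rational $\ell$ for which $\bar w^0_\ell$ is constant. Put $H_1=H\cap M_0$, and let $H'$ be a complement to $H_1$ in $H$. Lemma 1 and the derivations along $L_1$ give
$$\operatorname{td}(S_0/G)\ge e'+\dim H',\qquad\operatorname{td}(S/S_0)\ge d-e'.\tag{2}$$

For the opposite bound, note that $w^0_{M_0}(Q)-w^0_{M_0}(Q(0))$ lies in the formal group, and that $H_1$ kills its logarithm. Truncating the logarithm gives $\dim H_1$ algebraic equations on $\Phi\times L_0$. Near $Q$ they converge, in the Gauss norm, to equations vanishing at $Q$ with independent differentials. By the implicit function theorem, points arbitrarily close to $Q$ lie on subvarieties of codimension $\dim H_1$. The field $S$ is finitely generated, so $\operatorname{td}(S/G)\le d+\dim H'$.

Thus equality holds in (2), which proves the second assertion. It also shows that $\ell(\bar\zeta)$ is algebraic over $S_0$ for $\ell\in L_1^\perp$. Taking a trace, the equations $\bar\partial_\xi f=\ell(\bar\xi)$ have a solution in the constant extension $S_0$ of $G$, hence in $G$. This proves the claim.

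We obtain new data $(G,\bar w^0,H',\operatorname{gr}W,z',L_1)$ over the algebraic closure of $K'$, with forms $\Theta'$.

**Step 3: comparing forms.** Let $u$ be a divisorial valuation of $G/K'$, and let $v'$ be the lexicographic composite of $v$ and $u$. We claim that
$$|\Theta|_{v'}=|\Theta|_v\,|\Theta'|_u.\tag{3}$$

Consider the fields in $\mathcal T$ dual to the functions $b(z)$, for $b$ in an orthonormal basis of $B$. They preserve the form $\Theta_w$ attached to $B_w$. Their reductions span $\mathcal T'$ and preserve $\bar\Theta_w$.

These reductions send each $b(z')$, for $b\in\operatorname{gr}B_w\cap L_1^\perp$, to a constant. So they also preserve $\Theta'_w$, wedged with a top form of $K'/K$. The ratio of the two top forms therefore lies in $K'(w)$. With Lemma 3(b), this gives (3).

**Step 4: applying the induction hypothesis.** If $K'\ne K$, induction gives $u$ and an admissible $N^u$ with $|\Theta'|_u=D'(N^u)=:\delta>1$.

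Suppose instead that $K'=K$. Then $e'=e$, $H'=H$ and $L_1=\operatorname{gr}L_0$, so $|\Theta|_v=D(N^\sharp)$. The norm $\max(1,N^\sharp)$ is admissible, since otherwise the leading term of some $\ell(z)$ would be an element of $K'$ transcendental over $K$. If $N^\sharp\ge1$ on $B$, the theorem follows.

Otherwise split the graded data into the parts of weight $<1$ and of weight $\ge1$. Both meet $\operatorname{gr}B$ nontrivially, the second because $|\Theta|_v>1$. Choose a nonzero form $\Theta'_P$ with $P$ a product of conormal forms. Adjoin to $K$ the functions $b(z')$ occurring in its first part.

This gives data of smaller transcendence degree, involving only the second part. Induction gives $u$ and $N^u$ on that part, with $|\Theta'|_u\ge\delta>1$, where $\delta$ is the corresponding value of $D$. Put $N^u=1$ on the first part.

**Step 5: conclusion.** In the lexicographic value group, put
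$$N'(\ell)=\max\big(N(\ell),\,N^\sharp(\ell)N^u(\bar\ell)\big).$$
Let $\ell\in L_0^\perp$, and let $f$ be the reduction of $\ell(z)$ at size $N(\ell)$.

- If $N^\sharp(\ell)<N(\ell)$, then $f\in K'$.
- If $N^\sharp(\ell)=N(\ell)$, then $\bar\partial_\xi f=\bar\ell(\bar\xi)$. Hence $\bar\ell$ has weight at least 1, it kills $L_1$, and $f-\bar\ell(z')\in K'$.

It follows that $N'$ is admissible for $v'$.

The same dichotomy applies to $b\in B$. So only the $b$ with $N^\sharp(b)=N(b)$ increase in norm, and their leading forms lie in $\operatorname{gr}B_w\cap L_1^\perp$, in weights at least 1. Since $N^u\ge1$, we get $D(N')\le D(N)\delta$.

Now (1) and (3) give $D(N)^\kappa\delta\le D(N)^\kappa\delta^\kappa$. Hence $\kappa=1$. ∎

## 4. Linear equations

The next lemma is a form of Gallinaro's theorem [Ga1].

**Lemma 6.** Let $L\subset\mathbb C^g$ lie in no rational hyperplane and be transversal to $W\subset E^g$. Then $W+\exp L=E^g$. If $Z\subset E^g$ has $\dim Z<\dim W$, then $Z+\exp L$ is meagre in every coset of the closure $\mathcal G$ of $\exp L$.

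*Proof.* Put $d=\dim L$. Consider the map $(x,w)\mapsto w-\exp x$ on $\{x\in L:|x|\le\rho\}\times W$. Its mean number of preimages is $c\rho^{2d}$ with $c>0$.

Given a target $b$, choose a point $a$ with at least half that many preimages, and join it to $b$ by a segment. For almost every $a$, the segment without $b$ avoids the images of the critical and singular loci, and has finite preimage in the boundary $|x|=\rho$.

That boundary is covered by $O(\rho^{2d-1})$ unit balls, on which the map varies in one definable family. By uniform finiteness, the number of preimages changes by $O(\rho^{2d-1})$ along the segment. For large $\rho$ it stays positive, and compactness gives a preimage of $b$.

Suppose the second assertion fails. By definable choice, on an open part of a coset there is a real-analytic map $\sigma$ into $Z$ with $\sigma(a)=a+\exp x(a)$ and $x(a)\in L$. Let $M_0$ be the space of rational forms constant on $\sigma$.

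Under $M_0$, the spaces $L$ and $\operatorname{Lie}\mathcal G$ have the same image. That image is the Lie algebra of an abelian subvariety. It is rational because $\operatorname{End}E=\mathbb Z$, so it is everything. Hence $M_0\cap L^\perp=0$.

Let $\mathfrak g$ be the complex span of $\operatorname{Lie}\mathcal G$. Lemma 1, with $z=0$ and $H=\mathfrak g^\perp$, gives $\dim Z\ge\dim\mathfrak g^\perp+\dim(\mathfrak g/L)=\dim W$, a contradiction. ∎

## 5. Solving one step

### 5.1 Conventions

Let ${}^*\mathbb R$ be an $\aleph_1$-saturated ultrapower and let $R$ be an infinite integer. Put
$$\mathcal O=\{x:|x|\le R^C\text{ for some }C\in\mathbb N\},$$
with maximal ideal $\mathfrak m$. Then $\mathbf R=\mathcal O/\mathfrak m$ is an elementary extension of $\mathbb R_{\rm an}$ [DL].

Put $\mathbf C=\mathbf R(i)$, $\mathbf Z={}^*\mathbb Z\cap\mathcal O$ and $\mathbf Q=\operatorname{Frac}\mathbf Z$. The map $\exp$ is defined on $\mathbf C$, and is definable on balls of finite radius.

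We use the following consequence of [DL] and Baire's theorem. Given countably many bounded definable functions and nowhere dense definable sets in a unit ball, some point has an infinitesimal neighbourhood which avoids the sets and on which the functions have constant standard parts. Call such a point *general*.

From now on $K\subset\mathbb C$ is countable, algebraically closed and closed under $\exp$, and $E$ is defined over it. We may enlarge it finitely many times.

A *system* is a homomorphism $\ell\mapsto p_\ell$ from a finite-dimensional $\mathbb Q$-space $M$ to the points of $\mathbb G_a\times E$ over an extension of $K$. It must be additively free and rotund over $K$, with $\operatorname{td}(p/K)=\dim M$. We identify systems that differ by constant exponential points. Each lattice in $M$ gives a *model*, the locus over $K$ of a basis. A solution on a model is *generic* if it is generic over $K$.

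A subspace $M'$ is *tight* if $\operatorname{td}(p_{M'}/K)=\dim M'$. By submodularity, tight subspaces are closed under sum and intersection, and any two are algebraically independent over their intersection.

A *step* is a minimal inclusion $M'\subsetneq M''$ of tight subspaces. Put $\beta=\operatorname{td}(z_{M''}/K(p_{M'}))$. If $\beta=0$, the step is *trivial*: it adds one algebraic $z$ and one generic $w$. Otherwise no new $z_\ell$ is algebraic over $K(p_{M'})$.

For tight $M'$, let $\beta(M')$ be the sum of the numbers $\beta$ along a series of steps from $0$ to $M'$. By Jordan–Hölder, this does not depend on the series.

A nontrivial step $q\subset(q,p)$ is *prepared* if the following holds for each choice of new generators and all sufficiently fine models of $q$. Take any $R$, any generic solution of $q$ in $\mathbf C$, any component of the fibre above it, and any countable subfield of $\mathbf C$. Then there is a box in some $\mathbf C^e$, divided into $R^{2e}$ equal cells. Each cell contains a point $x$ labelling a solution on that component which is generic over that subfield. Moreover, one of the following holds:

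- **(S1)** some new $w_\ell$ is given by a nonconstant definable holomorphic function of $x$;
- **(S2)** $e=\beta$, and $x$ is given by fixed algebraic functions of $q$ and $z$.

Being prepared is preserved under independent extensions of $q$.

### 5.2 The boundary system

Fix a nontrivial step $q\subset(q,p)$. Work over $k=\overline{K(q)}$, with the new coordinates indexed by $M=\mathbb Q^n$.

For a flag $0=M_0\subset M_1\subset\cdots$ which eventually equals $M$, put $F_0=k$ and $F_i=\overline{k(z_{M_i},w_{M_{i-1}})}$. After extending scalars, there is a *graded map*
$$\bigoplus_iM_i/M_{i-1}\longrightarrow\bigoplus_i\Omega_{F_i/F_{i-1}},\qquad(\ell_i)\mapsto(dz_{\ell_i}-\omega_{\ell_{i-1}}).$$
If such a map is injective, the point is rotund. To see this, pass to the associated graded of $dz(M')+\omega(M')$. This remains true if the fields $F_i$ are enlarged.

The next proof resembles Murota's combinatorial relaxation for matrix pencils.

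**Lemma 7.** For some flag, the graded map is bijective.

*Proof.* Maximise $\sum_i(\dim M_i-\operatorname{td}(F_i/k))$, which is at most $n$ by rotundity. Put $H_0=0$ and
$$H_j=\{\ell\in(M_j/M_{j-1})\otimes F_j:\ dz_\ell\in\omega(H_{j-1})\}.$$
Both sides of the graded map have dimension $n$. So it suffices to show that $\omega$ is injective on every $H_i$.

Suppose this fails at $i$. Put $M'_j=0$ for $j>i$. For $j=i,i-1,\dots,1$, let $c_j$ be the dimension of the kernel of $\omega$ on $H_j$, relative to $F_j(z_{M'_{j+1}})$. Lemma 2(a) gives a rational $M'_j\subset M_j/M_{j-1}$ with
$$c_j=\dim(H_j\cap M'_j)-\operatorname{td}\big(w_{M'_j}/F_j(z_{M'_{j+1}})\big).$$
With $c_0=0$, the definition of $H_j$ gives
$$\dim(H_j\cap M'_j)\le\dim M'_j-\operatorname{td}(z_{M'_j}/F_{j-1})+c_{j-1}.$$
Add these relations. They show that replacing each $M_j$ by the preimage of $M'_j$ increases the maximised sum by at least $c_i>0$, a contradiction. ∎

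Let $r$ be least with $M_r=M$. Let $W$ be a general fibre of $p$ over $F_r$, in coordinates complementary to $M_{r-1}$. Its codimension is positive, because the step is minimal and nontrivial.

By Lemma 7, Theorem 5 applies over $F_{r-1}$ to a model of $F_r$, with $w^0=w_{M_{r-1}}$, $H=H_{r-1}$ and $L_0=0$. Let $(v,N)$ be the resulting pair. Let $M_b\subsetneq M$ be the sum of $M_{r-1}$ and the part of weight 1.

The equality $|\Theta|_v=D(N)$ provides conormal spaces of the factors of $\operatorname{gr}W$ for which the leading form of $\Theta$ is nonzero. Let $b_1,\dots,b_e$ be bases of those of weight greater than 1. Let $y_2,\dots,y_e$ be monomials of absolute value 1 in the $b_j(z)$, with independent residues.

Apply to $\bar z$ those derivations of the residue field $\bar F_r$ over $F_{r-1}(\bar y)$ which are killed by the forms from $H$. Nonvanishing of the leading form says that the resulting space $L_b$ is transversal to the weight-1 factor of $\operatorname{gr}W$.

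Put $M_t=\{\ell\in M_b:\bar z_\ell\in k\}$. Then $M_t\cap M_{r-1}=0$, so we can write $M_b=M_t\oplus M_*$ with $M_{r-1}\subset M_*$. Extend $q$ by trivial steps so that it contains the residues $\bar z_{M_t}$, and subtract the corresponding points from $p$. Then $\bar z_{M_t}=0$.

Since $M_t$ kills $L_b$, the point $w_{M_t}$ is generic over $F_r$. By Lemma 1, so is the formal series $\exp z_{M_t}$ in the completion at $v$. We identify these two points, which extends $v$.

The space $L_b$ is transversal to the generic fibre over $w_{M_t}$. By Lemma 3(a), it is transversal to a component of the reduction of that fibre. Extend $v$ to $\overline{k(z,w_{M_b})}$ along this component.

Let $\bar p$ be the residue of $p_{M_*}$. Its graded map over $k(\bar y)$ is injective, for the flag $M_1,\dots,M_{r-1},M_*$ and the corresponding residue fields. Lemma 2(b) and a dimension count now give:
$$\theta_{M_*},\ d\bar y_2,\dots,d\bar y_e\ \text{ form a basis of the differentials of the residue field over }k.\tag{4}$$

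By construction, $\bar p$ is additively free over $k$. Cut a model of the residue field by $e-1$ very general hyperplanes, and add their coefficients to $K$. This gives a system $(q,\bar p)$, the *boundary system*. It has $\dim M_*<n$ new coordinates.

### 5.3 From the boundary to solutions

For $M'\subsetneq M$, let $V(M')$ be the locus of $(z,w_{M'})$ over $k$, and put $d(M')=\dim V(M')-\dim M'\ge1$. Embed $k$ in $\mathbf C$ by a generic solution of $q$.

A *leaf* for $M'$ is a definable holomorphic immersion of a $d(M')$-dimensional ball into $V(M')$ which satisfies $w_{M'}=\exp z_{M'}$ and lies in no proper $k$-subvariety. By Lemma 2(c), no $z_\ell$ with $0\neq\ell\in M$ is constant on a leaf. By Lemma 1, a leaf is therefore Zariski dense over $\mathbf C$.

**Lemma 8.** Consider a leaf for $M'$ on the unit ball, and let $W$ be a general fibre of $p$ over $V(M')$. Suppose a norm on a complement of $M'$ has infinite weights $N_1\ll\dots\ll N_s$, and that in coordinates $x=(x_1,\dots,x_s)$:

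- the coordinates of $z$ of weight $N_i$ have derivative $O(N_i)$;
- $d(B_iz)=N_i(dx_i+o(1))$, where $B_i$ is a basis of a conormal space of the $i$-th factor $W_i$ of $\operatorname{gr}W$.

Then above the leaf there is a solution generic over any given countable field.

*Proof.* We use induction on $s$. Write $x=(x_1,x')$ and work near a general point. Take the derivative in $x_1$ of the coordinates of weight $N_1$, divide by $N_1$, and let $L$ be the image of its standard part. Then $L$ is transversal to $W_1$.

Let $M_a$ be the space of rational forms of weight $N_1$ which vanish on $L$. Restrict to a region with radii $\rho/N_1$ in $x_1$ and $1/N_1$ in $x'$. Here $\rho$ is infinite, but small enough that $z_{M_a}$ has finite oscillation.

By transversality, $W_1$ surjects onto the quotient given by $M_a$. So we may set $w_{M_a}=\exp z_{M_a}$. By Lemma 1, this is a leaf for $M'+M_a$.

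Move to a general point of this region. On its infinitesimal neighbourhood, the fibres $W_x$ in the remaining coordinates of weight $N_1$ have a constant standard part. By Lemma 3(a), some component $W'$ of that cycle is transversal to $L$. The proper subvarieties over the given countable field cut the $W_x$ in smaller cycles, which also have constant standard parts.

As $x_1$ ranges over this neighbourhood, the standard parts of $\exp z$ fill a coset of $\overline{\exp L}$, by saturation. By Lemma 6, for a suitable centre the limit equation $\exp z\in W'$ has a transversal solution at a smooth point outside all the smaller cycles. Rouché's theorem for analytic sets gives a true solution infinitely near it, and that solution is generic. This finishes the proof if $s=1$.

Otherwise, rescale $x$ by $N_1$. Since the limit solution is isolated, the nearby solution set is finite over an $x'$-ball of standard radius. Its component through the generic solution surjects onto that ball. Over a smaller ball of standard radius it has a holomorphic section $x_1(x')$, whose derivative is finite by Cauchy's estimate.

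This section is a leaf satisfying the hypotheses with weights comparable to $N_2/N_1,\dots,N_s/N_1$. ∎

**Proposition 9.** A nontrivial step is prepared over any independent extension of $q$ which contains its boundary system.

*Proof.* Refine the lattices so that all the direct sums in §5.2 are integral. A generic solution of the extension embeds the residue field of $v$ in $\mathbf C$. Every component of the fibre arises from some choice of this embedding.

Choose a uniformiser $\pi$, and lifts $\sigma$ of a transcendence basis of the residue field. All functions are Puiseux series in $\pi$. They are built from $\pi$ and $\sigma$ by algebraic operations and by $\exp$ of series without constant term. So they converge near a generic point of $\pi=0$.

After taking a root of $\pi$, we obtain by transfer a definable complex manifold over $\mathbf C$ with coordinates $(\pi,\sigma)$. On it $w_{M_t}=\exp z_{M_t}$. Near its centre, each nonzero function on $V(M_b)$ over $k$ is a power of $\pi$ times a unit.

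The centre satisfies $w_{M_*}=\exp z_{M_*}$. By (4), these equations cut out a polydisc with coordinates $(\pi,y)$. Away from $\pi=0$, its small balls are leaves for $M_b$.

The remaining coordinates of $z$ have the form $\pi^{-a_j}h_j$, with $a_j>0$ and $h_j$ holomorphic. The equality in Theorem 5 shows that some conormal form of the remaining fibre attains the largest pole order allowed by the $a_j$, with a unit as leading coefficient.

Take a box on which $|\pi|\asymp R^{-C}$. For the weights $|\pi|^{-a_j}$, the tangent spaces satisfy $\gamma\le R^{O(1)}$, with exponent independent of $C$. Apply Lemma 4, with the standard-part valuation, at the centre of any cell. It gives a stable norm differing from these weights by $R^{O(1)}$.

Make a linear change of coordinates of size $R^{O(1)}$, and shrink by $R^{-O(1)}$ so that second-order terms are negligible. For large $C$, the hypotheses of Lemma 8 hold on a ball inside the cell. So each cell labels a generic solution.

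If $M_b\neq0$, then (S1) holds for any nonzero $\ell\in M_b$. If $M_b=0$, then (S2) holds. ∎

A *chain* is a system built from $0$ by trivial and prepared steps.

**Lemma 10.** Every system embeds in a chain.

*Proof.* Suppose a tight subsystem $p'$ of $p$ embeds in a chain $q$. We extend the embedding to $p$, by induction on the number of new coordinates. We may assume that $p'\subset p$ is a step.

If the step is trivial and its new $z$ is independent of the $z$-coordinates of $q$ modulo $K$, adjoin it. If it is dependent, the corresponding point already lies in $q$, and its $w$ is generic over $p'$ by rotundity.

If the step is nontrivial, take $p$ independent from $q$ over $p'$. Add the trivial steps of §5.2. Embed the boundary system by induction, and then add $p$ independently. Proposition 9 applies. ∎

## 6. Generic solutions

Prepared steps produce generic solutions. It remains to show that the value $w=\exp z$ forced by a trivial step can be made generic. Coefficients of Liouville type may bring solutions extremely close to a subvariety, so we work both exactly and modulo $\mathfrak m$.

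Accordingly, $\mathbf F$ denotes either ${}^*\mathbb C$ or $\mathbf C$. In these two cases, "$\mathbf F$-rational" means defined over ${}^*\mathbb Q$ or over $\mathbf Q$. By (D), the elements $1,\tau,\tau^2$ satisfy no $\mathbf F$-rational linear relation.

### 6.1 Three lemmas

**Lemma 11.** Let $Z\subset\mathbf F^n$ be an irreducible variety. Suppose its lattice points are dense for the real Zariski topology. Then $Z$ is an affine space with $\mathbf F$-rational direction.

*Proof.* In lattice coordinates, the underlying real variety is $\mathbf F$-rational. So is its tangent space at a smooth lattice point. Consider the algebra of $\mathbf F$-rational $2\times2$ matrices which preserve this space, acting on each coordinate.

Its real span contains multiplication by $\tau$, so it has dimension 2 or 4. Dimension 2 would make $\tau$ quadratic. So the algebra is full, and the complex tangent space is $\mathbf F$-rational.

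By density, the Gauss map takes real values. It is holomorphic, so it is constant. ∎

Let $\mathcal S$ be a nonempty internal finite set of solutions with $z\in\mathcal O[i]^n$. Write $z=m+u$, with $m$ a lattice point and $u$ finite, and regard $m$ as a vector of $2n$ integers. An ultrafilter on the internal subsets of $\mathcal S$ defines a point $(p,m)$ in a further ultrapower, and hence also its reduction over $\mathbf R$.

**Lemma 12.** There is an ultrafilter, all of whose members have proportion at least $R^{-1/3}$, with the following properties over both ${}^*\mathbb R$ and $\mathbf R$:

- the o-minimal dimension of $m$ equals its transcendence degree;
- integer points are Zariski dense in the locus of $m$.

Consequently, for $M_c=\{\ell:w_\ell\in E(\mathbf F)\}$,
$$\operatorname{td}(p/K)\ge\operatorname{td}(p_{M_c}/K)+n-\dim M_c.\tag{5}$$

*Proof.* We use the determinant method of [PW], in Habegger's approximate form [Ha]. Fix a definable family of nowhere dense subsets of $[-1,1]^h$, and fix $\varepsilon>0$. There is $C$ such that the rational points of height at most $T$ within $T^{-C}$ of any member lie on $O(T^\varepsilon)$ hypersurfaces of degree at most $C$.

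Let $h$ be least such that, for every standard $\varepsilon>0$, some variety of dimension $h$ and standard degree contains $m$ for a proportion at least $R^{-\varepsilon}$ of $\mathcal S$. Then there is a standard $\varepsilon_0\in(0,1/2)$ such that every variety of smaller dimension carries a proportion less than $R^{-\varepsilon_0}$.

Apply the quoted result to each projection onto $h$ coordinates. It follows that a definable set of dimension less than $h$ has an $R^{-C}$-neighbourhood which carries a proportion less than $R^{-\varepsilon_0/2}$.

Take a variety of dimension $h$ carrying a proportion at least $R^{-\varepsilon_0/4}$. Take an ultrafilter on that part of $\mathcal S$ which contains no set of proportion below $R^{-\varepsilon_0/2}$. Then both dimensions of $m$ equal $h$, over both fields. The type of $m$ is finitely satisfied in $\mathbf Z^{2n}$, so its locus is defined over $\mathbf Q$ and has dense integer points.

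Finally, apply Lemma 1 to $(u,w)$ and the derivations compatible with definable functions. It gives $\operatorname{td}(p,m/\mathbf F)\ge n-\dim M_c+h$. Since $p_{M_c}$ is algebraic over $\mathbf F(m)$, inequality (5) follows. ∎

**Lemma 13.** Let $\phi_{i,C}(s,a)$, for $i,C\in\mathbb N$, be internal conditions which weaken as $C$ grows. Suppose each $s\in\mathcal S$ has a witness $a$ such that $\forall i\,\exists C\,\phi_{i,C}(s,a)$. Then on at least half of $\mathcal S$ there is an internal choice of witnesses, with $C$ depending only on $i$.

*Proof.* Choose $C_1,C_2,\dots$ successively so that the set of $s$ having a witness with these bounds keeps outer Loeb measure greater than $1/2$. Then apply saturation. ∎

### 6.2 Families through a generic solution

Let $p$ be a chain, indexed by $M$, all of whose models have Zariski dense solutions. By saturation there is a generic solution $p_0$ in ${}^*\mathbb C$, compatible across all models. Choose $R$ so large that $K(p_0)$ embeds in $\mathbf C$.

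Call a tight subspace $M_f$ *frozen* if, on a model of $p_{M_f}$ over $\mathbf C$, the component through $p_0$ of the fibre $w=w(p_0)$ is an affine space $A$ of dimension $\beta(M_f)$ with direction defined over $\mathbf Q$. The zero subspace is frozen. Fix a maximal frozen $M_f$.

Take a series of steps for $M_f$. Follow it by the sums of $M_f$ with the terms of the chain, omitting repetitions. Call the resulting series $(M^j)$. Its steps beyond $M_f$ are trivial or prepared. Choose models for these steps, from the last to the first, as fine as preparedness requires.

Let $V^0$ be the component through $p_0$ of the preimage of $A\times\{w_{M_f}(p_0)\}$. By generic smoothness and Stein factorisation, the fibres of the successive projections of $V^0$ over $K$-generic points are nonempty unions of components of the original fibres.

We construct *families*: internal finite sets of exact solutions whose reductions are generic and lie on the projections of $V^0$. A generic solution in $\mathbf C$ lifts to an exact one, over a given exact base point, by Lemma 2(b) and the implicit function theorem.

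**The frozen part.** Choose a basis $a_i\in\mathbf Z^{\dim M_f}$ of the direction of $A$. Take the points
$$z(p_0)+\sum(n_i+n'_i\tau)a_i,\qquad0\le n_i,n'_i<R,$$
with $w=w(p_0)$. A nonzero function over $K$ is nonzero at $p_0$. So it has size at least $R^{-C}$ on all but a proportion $O(1/R)$ of these points, for some $C$. By saturation, we can keep an internal set of at least half the points, all generic, and lift them.

**Prepared steps.** Above each member choose a box, and then one solution for each cell. By Lemma 13 we can do this internally, with uniform bounds, losing only a constant proportion.

**Trivial steps.** Choose a branch of the new $z$ on the projection of $V^0$, and put $w=\exp z$. Proposition 15 will show that at least half of these points can be kept.

**Lemma 14.** Let a family on $M'$ be extended by a trivial step to $M''$. Suppose an internal subset of proportion at least $1/\log R$ lies, in $\mathbf F$, on a proper $K$-subvariety. Take the point of Lemma 12 on this subset. Then:

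(a) $M_c$ is tight, $M_c\not\subset M'$, and $\operatorname{td}(p_{M_c}/K)<\dim M_c$ at this point;

(b) for each tight $M_g\subset M_c$, the locus of $z_{M_g}$ over $\mathbf F$ is an affine space of dimension $\beta(M_g)$ with $\mathbf F$-rational direction.

*Proof.* (a) The strict inequality follows from (5). The point is generic on $M'$, so rotundity forces $M_c\cap M'$ to be tight and of codimension 1 in $M_c$. It also forces $z_{M_c}$ to be algebraic over $p_{M_c\cap M'}$. Hence $M_c$ is tight in the system.

(b) Each step of the series $M_g\cap M^j$ becomes a step of $(M^j)$ after independent base change. Since $w_{M_g}$ is constant, the locus has dimension at most $\beta(M_g)$.

For the lower bound, note that a definable set which contains no cell of a box meets only a proportion $O(1/R)$ of the cells, since its frontier must meet them. This applies to sufficiently small sublevel sets of nonzero polynomials and of nonconstant holomorphic functions. The ultrafilter avoids all such sets, even when they depend on the preceding point.

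So none of the steps has type (S1), since $w_\ell$ would be determined up to finitely many choices by the preceding point. Each step of type (S2), and each step inside $M_f$, contributes $2\beta$ to the real transcendence degree of the reduction of $z_{M_g}$. The exact transcendence degree is at least as large.

Thus the locus has dimension $\beta(M_g)$, and $z_{M_g}$ is generic in it as a real variety. Since $z_{M_g}-m_{M_g}$ is constant, Lemmas 11 and 12 apply. ∎

**Proposition 15.** The construction yields a family on all of $M$.

*Proof.* Consider a trivial step. Suppose that for each nonzero function $f$ over $K$ there is $C$ such that $|f|<R^{-C}$ on a proportion less than $1/\log R$. Then saturation lets us keep half the points.

Otherwise, by overspill, Lemma 14 applies with $\mathbf F=\mathbf C$, and $M_c\supsetneq M_f$. Let $M_g$ be the first term $M_c\cap M^j$ strictly containing $M_f$. Let $Z$ be the affine locus of $z_{M_g}$. We show that $M_g$ is frozen, contradicting maximality.

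The image of $V^0$ under $z_{M_g}$ is irreducible of dimension $\beta(M_g)$, and its closure contains $Z$. So its closure equals $Z$.

If the step $M_f\subset M_g$ is trivial, the new $w$ is unconstrained. The fibre through $p_0$ is then $Z\times\{w(p_0)\}$.

If the step is nontrivial, our point is $K$-generic on $M_g$ and lies on a fibre of $w$ of dimension $\beta(M_g)$. The same therefore holds for the generic point $p_0$. The component of that fibre through $p_0$ lies over $A$, hence in the closure of the projection of $V^0$. By dimension, it is $Z\times\{w(p_0)\}$. ∎

### 6.3 Proof of Theorem A

We show by induction on length that all models of a chain have Zariski dense solutions. Throughout, $K$ may be taken to contain the coefficients of any subvariety we wish to avoid.

If the last step is prepared, apply its definition to $p_0$, lift the resulting solution, and transfer to $\mathbb C$.

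Suppose the last step is trivial. Take the family of Proposition 15 for the preceding chain, and extend it by this step. Suppose all its points lie exactly on a proper $K$-subvariety. Apply Lemma 14 with $\mathbf F={}^*\mathbb C$.

We claim, by induction along the series $M_c\cap M^j$, that the $z$-coordinates are algebraically independent over ${}^*\mathbb C$. Suppose this holds for a term $M_h$, and let $M_g$ be the next term. Since $M_h$ is tight and $w_{M_h}$ is constant, $w_{M_h}$ is defined over $K$. So the locus of $z_{M_g}$ over $K$ has dimension at most $\beta(M_g)$.

By Lemma 14(b), this locus is an affine space whose direction is defined over both $K$ and ${}^*\mathbb Q$, hence over $\mathbb Q$. By additive freeness it is the whole space. This proves the claim.

It follows that $\operatorname{td}(p_{M_c}/K)\ge\dim M_c$, contradicting Lemma 14(a). So some solution avoids the subvariety, and by transfer there is one in $\mathbb C$.

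By Lemma 10, every model of every system therefore has Zariski dense solutions. This proves Theorem A when $\dim V=n$.

If $\dim V>n$, cut $V$ down to dimension $n$ by very general hyperplanes. The section remains additively free, it remains rotund by Lemma 2(b), and it is not contained in a given proper subvariety of $V$. ∎
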